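\documentclass[reqno,12pt]{amsart}

\usepackage{amsfonts,amsthm,amsmath,amssymb}
\usepackage[margin=1.25in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\PP}{\mathbb{P}}
\renewcommand{\AA}{\mathbb{A}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\Fbar}{\overline{\mathbb{F}}_q}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bc}{\mathbf{c}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ch}{char}

\begin{document}

\title[Algebraic points of fixed degree]
{Counting algebraic points of fixed degree\\ on hypersurfaces over function fields}
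\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We find the asymptotic number of algebraic points over $\FF_q(t)$, of any fixed
degree and large height, on a smooth hypersurface of low degree over a large
finite field $\FF_q$.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A projective variety over a global field has only finitely many algebraic points
of given degree and bounded height. Their number is understood for many Fano
varieties when the degree is one, but little is known in higher degree. The
problem of finding an asymptotic formula goes back to Schmidt \cite{schmidt1}.
Even for projective space, almost all of the existing formulae need the dimension
to exceed the degree of the points. We shall solve the function field version of
this problem, in every degree, for smooth hypersurfaces over a large finite field
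whose dimension is at least a fixed multiple of their degree.

Let $K=\FF_q(t)$ and let $X\subset\PP^{n-1}$ be a smooth hypersurface of degree
$d\geq 1$, defined over $\FF_q$. By a \emph{point of degree $m$} we mean a closed
point of $X_K$ whose residue field $E$ has degree $m$ over $K$. The field $E$ is
the function field of a smooth connected projective curve $C$ over $\FF_q$, and
the point extends to a morphism $f:C\to X$. Its \emph{height} is the degree of
$f^*\cO(1)$, measured over $\FF_q$. Let $N_m(e)$ be the number of points of degree
$m$ and height $e$. We seek its behaviour as $e\to\infty$.

Most previous work concerns $\PP^N$ over a number field. Schmidt \cite{schmidt2}
dealt with $m=2$ over $\QQ$, and Masser and Vaaler \cite{MV} with $N=1$. Over
$\QQ$, Gao \cite{gao} obtained an asymptotic formula for $N>m$, together with the
order of magnitude in the remaining cases. Other ground fields were taken up by
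Widmer \cite{widmer} and Guignard \cite{guignard}. Over function fields, Thunder
and Widmer \cite{TW} gave an asymptotic formula for $N>2m+2$, and Kettlestrings
and Thunder \cite{KT} treated $m=2$. Beyond projective space there are results for
quadratic points on certain surfaces, due to Le Rudulier \cite{LR} and to
Balestrieri, Destagnol, Lyczak, Park and Rome \cite{BDLPR}. We know of no
asymptotic formula with $m\geq 2$ for a Fano hypersurface of degree at least $3$,
nor of one for $\PP^N$ with $m\geq N\geq 3$.

Two constants enter our answer. For $E$ and $C$ as above, put
$$
\nu_E=\dim_{\FF_q}H^0(C,\cO_C),\qquad g_E=\dim_{\FF_q}H^1(C,\cO_C).
$$
Thus $C$ is a geometrically connected curve of genus $g_E/\nu_E$ over the field
with $q^{\nu_E}$ elements. A closed point $v$ of $C$ has a residue field $\FF_v$,
of cardinality $q_v$. The constant of Peyre \cite{peyre} for $X$ over $E$ takes
the form
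$$
c_E=\frac{\#\Pic^0(C)\,q^{(n-1)(\nu_E-g_E)}}{q^{\nu_E}-1}
\prod_v\left(1-\frac1{q_v}\right)\frac{\#X(\FF_v)}{q_v^{n-2}}.
$$
We set
$$
A_m(e)=\sum_{\substack{[E:K]=m\\ \nu_E\mid e}}\frac{c_E}{\#\Aut(E/K)},
\qquad
B_m=\frac{q^{m+1}}{(q-1)\zeta_K(m+1)}\sum_{\ell\subset X_K}q^{-\binom{m+1}{2}h(\ell)}.
$$
The first sum is over isomorphism classes of extensions, and it depends only on
$e$ modulo $m$. The second is over the lines on $X$ defined over $K$, with
$h(\ell)$ the height in the Pl\"ucker embedding. Finally, let
\begin{equation}\label{eq:n0}
n_0(d)=\max\{12d,240\}.
\end{equation}

\begin{theorem}\label{thm:all}
Let $m\geq 2$ and $n\geq n_0(d)$. Assume that $\ch(\FF_q)>\max\{d,m\}$ and that
$q$ is sufficiently large in terms of $d$, $m$ and $n$. Then, as $e\to\infty$,
$$
N_m(e)\sim
\begin{cases}
A_m(e)\,q^{(n-d)e} &\text{if $m+1<n-d$},\\
(A_m(e)+B_m)\,q^{(n-d)e} &\text{if $m+1=n-d$},\\
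B_m\,q^{(m+1)e} &\text{if $m+1>n-d$}.
\end{cases}
$$
In each case the series that occur converge to positive numbers.
\end{theorem}

The condition on $n$ does not involve $m$. Taking $d=1$, we obtain an asymptotic
formula in every degree on $\PP^N$, for $N\geq 238$.

A point of degree $m$ gives a $K$-point on the symmetric power $\Sym^mX$, of
anticanonical height $q^{(n-d)e}$. The conjecture of Batyrev and Manin \cite{BM}
therefore predicts the order of magnitude $q^{(n-d)e}$, once a proper closed subset
of $\Sym^mX$ has been discarded. Theorem~\ref{thm:all} shows that something has to
be discarded exactly when $m\geq n-d$. We can confirm the prediction far beyond
this threshold. Let $N_m^*(e)$ count those points of degree $m$ and height $e$
whose $m$ conjugates impose independent conditions on forms of degree
$\lfloor n/10\rfloor$.

\begin{theorem}\label{thm:general}
Under the hypotheses of Theorem \ref{thm:all}, suppose also that
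$m\leq 10^{\lfloor n/10\rfloor}$. Then $N_m^*(e)\sim A_m(e)\,q^{(n-d)e}$ as
$e\to\infty$.
\end{theorem}

We have not been able to prove a result of this second kind for all $m$. Our
arguments also say nothing about small $q$ or about number fields. No attempt has
been made to optimise \eqref{eq:n0}.

As in the work of Schmidt and Widmer, we sort the points by their residue field.
Fields of small genus produce $A_m(e)$, and we handle them by the circle method.
The language of linear functionals on a curve comes from Browning and Sawin
\cite{BS} and Hase-Liu \cite{HL1}. The idea of bounding the exponential sums
through their singular loci is due to Pugin \cite{pugin} and Sawin \cite{sawin},
and Hase-Liu \cite{HL2} used it to treat $m=1$ with $n$ quadratic in $d$. We need
estimates that are uniform in the curve, with $n$ linear in $d$, and so we give
the argument in full. It rests on the classical degeneration of a rational normal
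curve to a chain of lines. Balanced tuples of indices, which describe this
degeneration, play a related role in work of Mishra \cite{mishra}.

Fields of large genus produce $B_m$. Here we follow Schmidt and Gao in describing
a point through the first successive minima of a lattice. Castelnuovo's method
shows that the resulting plane model is very singular unless the point lies on a
line, and a dimension count shows that very singular models are rare.

\section{Sorting by the residue field}\label{s:fields}

Let $F\in\FF_q[x_1,\dots,x_n]$ be a form defining $X$. Since $\ch(\FF_q)>d$, its
partial derivatives have no common zero away from the origin. We always take $q$
to be large in terms of $d$, $m$ and $n$. Implied constants may depend on
$d,m,n$ and $q$, with any further dependence shown by a subscript. The letter $c$
stands for a constant that depends at most on $d,m,n$, and not on $q$. Its value
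may change from line to line.

We start with the result that we need for a single curve. Let $C$ be a smooth,
projective, geometrically connected curve of genus $g$ over $\FF_q$. For a line
bundle $L$ of degree $e$ on $C$, put
$$
M(L)=\#\{\x\in H^0(C,L)^n:F(\x)=0\},\qquad \rho=(n-d)e+(n-1)(1-g).
$$
Let $\Sigma$ be a finite set of closed points of $C$ and let
$\bb=(\bb_v)_{v\in\Sigma}$, where $\bb_v\in(L|_v)^n$ is a non-zero solution of
$F(\bb_v)=0$. We write $M(L;\bb)$ for the number of solutions $\x$ that take the
value $\bb_v$ at each $v\in\Sigma$. Lastly, let
$$
\sigma_v=\frac{1-q_v^{-1}}{1-q_v^{d-n}}\cdot\frac{\#X(\FF_v)}{q_v^{n-2}}.
$$

\begin{theorem}\label{thm:curve}
Let $n\geq 12d$ and $\ch(\FF_q)>d$, with $q$ sufficiently large in terms of $d$
and $n$. Then $|\sigma_v-1|\leq (q_v^2-1)^{-1}$ and the following hold.
\begin{itemize}
\item[(i)] If $e\geq\max\{2g,1\}$ then $M(L)\leq(\zeta_C(2)+1)q^{\rho+(2d+1)g}$.
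\item[(ii)] For fixed $C$ and $\Sigma$, and uniformly in $L$ and $\bb$,
$$
\lim_{e\to\infty}q^{-\rho}M(L;\bb)=\prod_{v\in\Sigma}q_v^{1-n}\prod_{v\notin\Sigma}\sigma_v.
$$
\item[(iii)] The hypersurface $X$ contains a line defined over $\FF_q$.
\end{itemize}
\end{theorem}

This is proved in \S\S\ref{s:circle}--\ref{s:minor}. We now draw out its
consequences. Let $E/K$ have degree $m$, with associated cover $\pi:C\to\PP^1$,
and write $g=g_E$ and $\nu=\nu_E$. Degrees and dimensions are measured over
$\FF_q$. At most $m$ places of $E$ lie above each place of $K$, so that
\begin{equation}\label{eq:zeta}
\zeta_C(2)\leq\zeta_K(2)^m\ll 1.
\end{equation}
We apply Theorem \ref{thm:curve}(i) over $\FF_{q^\nu}$ when $2g\leq e$, and
Clifford's inequality $h^0(L)\leq e/2+\nu$ otherwise. For $e\geq1$ this gives
\begin{equation}\label{eq:M}
M(L)\ll
\begin{cases}
q^{(n-d)e-(n-2d-2)g}&\text{if $2g\leq e$},\\
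q^{ne/2}&\text{if $2g>e$}.
\end{cases}
\end{equation}
A point of degree $m$ determines a pair $(E,L)$ up to isomorphism, with
$L=f^*\cO(1)$. Each pair arises from at most $M(L)$ points.

\begin{lemma}\label{lem:fields}
There are $O(q^{4g})$ pairs $(E,L)$ with $[E:K]=m$, $g_E=g$ and $\deg L=e$.
\end{lemma}

\begin{proof}
We count covers by their monodromy, as in Ellenberg and Venkatesh \cite{EV}. The
discriminant of $E/K$ is an effective divisor on $\PP^1$ of degree $2g-2\nu+2m$,
for which there are $O(q^{2g})$ choices. The cover is tame, since $\ch(\FF_q)>m$.
By \cite[Exp.~XIII, Cor.~2.12]{SGA1}, the tame fundamental group of the complement
of the discriminant has at most $2g+2m+1$ topological generators, one of them a
lift of Frobenius. Hence there are $O(m!^{2g})$ fields with a given discriminant.
The Riemann hypothesis for $C$ gives $\#\Pic^0(C)\leq(4q)^g$, and the lemma
follows for $q\geq 4m!^2$.
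\end{proof}

On combining this with \eqref{eq:M}, we see that for any $\gamma>0$
\begin{equation}\label{eq:middle}
\#\{\text{points of degree $m$ and height $e$ with $e/2<g\leq\gamma e$}\}
\ll q^{(4\gamma+n/2)e}.
\end{equation}

\begin{lemma}\label{lem:small}
The series $A_m(e)$ converges to a positive number. The number of points of degree
$m$ and height $e$ with $2g\leq e$ is $(A_m(e)+o(1))q^{(n-d)e}$.
\end{lemma}

\begin{proof}
Fix $E$. There are no line bundles of degree $e$ unless $\nu\mid e$, in which case
there are $\#\Pic^0(C)$. By M\"obius inversion over effective divisors $D$, the
number of morphisms $C\to X$ of degree $e$ is
$$
\frac1{q^\nu-1}\sum_{\deg L=e}\ \sum_{D}\mu(D)\bigl(M(L(-D))-1\bigr).
$$
We have $M(L')-1\ll_E q^{(n-d)\deg L'}$ for every line bundle $L'$, and
$\sum_D\mu(D)q^{-(n-d)\deg D}$ converges absolutely to $\prod_v(1-q_v^{d-n})$. Thus
Theorem \ref{thm:curve}(ii), with $\Sigma$ empty, shows that there are
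$(c_E+o(1))q^{(n-d)e}$ morphisms when $\nu\mid e$. A morphism whose generic point
is defined over a proper subextension comes from one of degree at most $e/2$, and
there are $O_E(q^{(n-d)e/2})$ of these. Each point with residue field $E$
corresponds to $\#\Aut(E/K)$ of the remaining morphisms.

By \eqref{eq:M} and Lemma \ref{lem:fields}, the fields with a given $g\leq e/2$
together contribute
\begin{equation}\label{eq:tail}
O\bigl(q^{(n-d)e}q^{-(n-2d-6)g}\bigr).
\end{equation}
Since $n>2d+6$, the series converges and we may sum over $E$ by dominated
convergence, along each residue class of $e$ modulo $m$. Every $c_E$ is positive
by the bound for $\sigma_v$, and the field $K(t^{1/m})$ occurs for every $e$.
\end{proof}

Call a pair $(E,L)$ \emph{generating} if $L$ has non-zero global sections and
their ratios generate $E$ over $K$. A pair that comes from a point of degree $m$
has this property. The \emph{rank} $r$ of the pair is the dimension of the
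$K$-span of $H^0(C,L)$ in the generic fibre of $L$. For a generating pair with
$m\geq2$ we have $r\geq 2$. The next result is a form of Castelnuovo's bound.

\begin{lemma}\label{lem:genus}
Let $(E,L)$ be a generating pair of rank $r$, with $\deg L=e$.
\begin{itemize}
\item[(i)] If the products of $j$ global sections span the generic fibre of $L^j$
over $K$, then $g\leq je$.
\item[(ii)] We have $g\leq 2me/r$.
\end{itemize}
\end{lemma}

\begin{proof}
In (i) the bundle $\pi_*L^j$ is generically generated by its sections, so it is a
sum of $m$ line bundles of non-negative degree. Hence
$je+\nu-g=\chi(L^j)\geq m\geq \nu$.

For (ii) we use a non-zero section to identify the generic fibre of $L$ with $E$.
The span $V$ of the sections then contains $1$ and generates $E$. We appeal to the
linear form of Kneser's theorem, due to Hou, Leung and Xiang \cite{HLX}. It states
that if $U,U'$ are non-zero $K$-subspaces of a finite separable extension, and $H$
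is the subfield of elements stabilising $UU'$, then
$\dim UU'\geq\dim U+\dim U'-\dim H$.

Suppose that $V^{j+1}\neq E$ and let $H$ be its stabiliser. Then $H\neq E$, so $V$
is not contained in $H$, and therefore $\dim VH\geq\max\{r,2\dim H\}$. Taking
$U=V^j$ and $U'=VH$ gives $\dim V^{j+1}\geq\dim V^j+r/2$. It follows that
$\dim V^j\geq(j+1)r/2$ whenever $j\geq 1$ and $V^j\neq E$. Thus $V^j=E$ for
$j=\lfloor 2m/r\rfloor$, and (i) applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
Put $j=\lfloor n/10\rfloor$. The points counted by $N_m^*(e)$ have $g\leq ne/10$,
by Lemma \ref{lem:genus}(i). According to \eqref{eq:middle}, there are
$O(q^{9ne/10})$ such points with $2g>e$. This is negligible because $n\geq12d$. In
view of Lemma \ref{lem:small} and \eqref{eq:tail}, it remains to show that for
fixed $E$ only $o(q^{(n-d)e})$ points fail to impose independent conditions.

Let $Y\subset\AA^n$ be the cone over $X$. Let $Y'\subset Y^m$ be the closed subset
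on which the matrix of values of the monomials of degree $j$ has rank less than
$m$. The coordinate ring of $Y$ has dimension at least
$\binom{n-2+j}{j}\geq10^j\geq m$ in degree $j$. Hence $Y'$ is a proper subset of
the irreducible variety $Y^m$.

Choose a place $w$ of $K$ that splits completely in $E$, and let $\Sigma$ consist
of the places above it. For a point of the kind in question, the map
$\Sym^j(\cO^n)\to\pi_*L^j$ has rank less than $m$ generically, and so also at $w$.
After trivialising $L$ at $\Sigma$, its value $\bb$ therefore lies in $Y'(\FF_w)$,
a set with $O(q_w^{m(n-1)-1})$ elements. By Theorem~\ref{thm:curve}(ii), the number
of these points is $O_E(q_w^{-1}q^{(n-d)e})$ once $e$ is large in terms of $E$ and
$w$. The Chebotarev density theorem allows us to take $q_w$ as large as we please.
\end{proof}

\section{The circle method on a curve}\label{s:circle}

We turn to Theorem \ref{thm:curve}, and until the end of \S\ref{s:minor} the curve
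$C$ is geometrically connected of genus $g$. When $d=1$ we have $\sigma_v=1$ and
the theorem follows from Riemann--Roch. We therefore assume that $d\geq2$ and
$e\geq\max\{2g,1\}$.

For a form $G$ of degree $d$ on a vector space over $\Fbar$, let $s(G)$ be the
codimension of its \emph{singular locus}, which is the cone where all its partial
derivatives vanish. Fix a non-trivial character $\psi:\FF_q\to\CC^*$. The
following estimate is due to Katz \cite[Thm.~4]{katz1}, the shape of the constant
coming from \cite[Thm.~12]{katz2}.

\begin{lemma}\label{lem:katz}
Let $G$ be a form of degree $d$ in $N$ variables over $\FF_q$, where
$\ch(\FF_q)>d$, and let $G'$ be a polynomial of degree less than $d$. Then
$$
\Bigl|q^{-N}\sum_{\x\in\FF_q^N}\psi(G(\x)+G'(\x))\Bigr|\leq c^Nq^{-s(G)/2},
$$
with $c$ depending only on $d$.
\end{lemma}

Let $N=nh^0(L)$, so that $N\leq2ne$. For a linear functional $\alpha$ on
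$H^0(C,L^d)$ we put
$$
S(\alpha)=q^{-N}\sum_{\x}\psi(\alpha(F(\x))),
$$
where $\x$ runs over the elements of $H^0(C,L)^n$ with value $\bb$ on $\Sigma$.
Since $\rho=N-h^0(L^d)$, orthogonality yields
\begin{equation}\label{eq:orth}
q^{-\rho}M(L;\bb)=\sum_\alpha S(\alpha).
\end{equation}
Write $s(\alpha)$ for $s(G)$, where $G(\x)=\alpha(F(\x))$ is regarded as a form on
$H^0(C,L)^n$. The condition on $\Sigma$ is detected by an average of additive
characters, whence Lemma~\ref{lem:katz} gives
\begin{equation}\label{eq:S}
|S(\alpha)|\leq c^eq^{-s(\alpha)/2}.
\end{equation}

For the rest of this section we suppose that
\begin{equation}\label{eq:range}
g\leq\frac{e}{64d^3},\qquad \sum_{v\in\Sigma}\deg v\leq\frac e4.
\end{equation}
Say that $\alpha$ \emph{factors through} an effective divisor $Z$ on $C_{\Fbar}$
if it vanishes on $H^0(L^d(-Z))$. The \emph{major arcs} consist of those $\alpha$
that factor through a divisor of degree at most $e/2$. All other $\alpha$ form the
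\emph{minor arcs}.

If $\alpha$ factors through two such divisors $Z$ and $Z'$, then it factors through
$\min(Z,Z')$, because $H^1(L^d(-\max(Z,Z')))=0$. So there is a least such divisor,
and it is defined over $\FF_q$. Trivialise $L$ over each completed local ring
$\cO_v$. The functionals with least divisor $Z$ then correspond to tuples
$(\beta_v)$ of $\FF_q$-linear maps $\beta_v:\cO_v\to\FF_q$ of conductor $\ord_vZ$.
Here the conductor is the least $j\geq0$ for which $\beta_v(\mathfrak m_v^j)=0$.
Moreover, \eqref{eq:range} ensures that $H^0(C,L)$ surjects onto the sections of
$L$ over $Z+\sum_{v\in\Sigma}v$. The major arcs therefore contribute
\begin{equation}\label{eq:major}
\sum_{\deg Z\leq e/2}\ \prod_vT_v(\ord_vZ),\qquad
T_v(j)=\sum_{\beta}\int_{\Omega_v}\psi(\beta(F(\x)))\,\mathrm d\x,
\end{equation}
to \eqref{eq:orth}. In $T_v(j)$ the sum is over $\beta$ of conductor $j$, and
$\cO_v^n$ has measure $1$. The set $\Omega_v$ is $\cO_v^n$ if $v\notin\Sigma$, and
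is the residue class of $\bb_v$ otherwise.

For $J\geq1$, the sum $\sum_{j\leq J}T_v(j)$ is $q_v^J$ times the measure of the
set of $\x\in\Omega_v$ with $F(\x)\in\mathfrak m_v^J$. If $v\in\Sigma$ this equals
$q_v^{1-n}$, by Hensel's lemma. In that case $T_v(0)=q_v^{-n}$ and $T_v(1)$ are
independent of $\bb$, and $T_v(j)=0$ for $j\geq2$. If $v\notin\Sigma$ we sort $\x$
by its valuation to find that
$$
\sum_{j\geq0}T_v(j)=q_v^{1-n}(q_v-1)\#X(\FF_v)\sum_{i\geq0}q_v^{-i(n-d)}=\sigma_v.
$$

Next let $v\notin\Sigma$ and $j\geq1$, and write
$\cO_v/\mathfrak m_v^j=\FF_v[z]/(z^j)$. A map $\beta$ of conductor $j$ is the trace
of an $\FF_v$-linear map $\beta'$ with $\beta'(z^{j-1})\neq0$. The form
$\beta'(F(\x))$ has $nj$ variables over $\FF_v$. It is singular precisely where
$z^j$ divides every $\partial_iF(\x)$, which is where $z^{\lceil j/(d-1)\rceil}$
divides $\x$. This locus has codimension at least $nj/d\geq12j$. Applying Lemma
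\ref{lem:katz} over $\FF_v$, we obtain
$$
|T_v(j)|\leq q_v^j\cdot c^{nj}q_v^{-6j}\leq q_v^{-2j}.
$$
The stated bound for $\sigma_v-1$ follows. We also see that \eqref{eq:major} has
modulus at most $\zeta_C(2)$ when $\Sigma$ is empty, and that in general it
converges to the product in Theorem \ref{thm:curve}(ii). It is left to us to
control the minor arcs.

\section{Singular loci}\label{s:sing}

All vector spaces and varieties in this section are taken over $\Fbar$. Every
component of a closed cone contains the origin. Hence codimension is subadditive
under intersections of cones, and does not increase when a cone is pulled back by
a linear map. In particular $s(G\circ\phi)\leq s(G)$ for any linear map $\phi$.
Since the dimension of the fibres in a closed family of cones is upper
semicontinuous, the condition $s(G)\leq s$ is closed. Finally, $s$ is additive on
sums of forms in disjoint sets of variables, and $s(F)=n$.

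We first show that $s(\alpha)$ can only be small on the major arcs.

\begin{lemma}\label{lem:inverse}
Let $a=d\,s(\alpha)+2g$ and assume that $e-a\geq\max\{2g,1\}$. Then $\alpha$
factors through a divisor of degree $(d-1)a$.
\end{lemma}

\begin{proof}
Restrict to vectors $\x=y\x_0$, where $y\in H^0(L)$ and $\x_0$ is a constant vector
with $F(\x_0)\neq0$. This shows that the cone
$$
Y=\{y\in H^0(L):\alpha(y^{d-1}y')=0\text{ for all }y'\in H^0(L)\}
$$
has codimension at most $s(\alpha)$. Write $L=L_1\otimes L_2$ with $\deg L_1=a$.
Then $L_2$ is globally generated, so it has sections $u_1,u_2$ with no common zero.
For each of $d$ distinct scalars $\lambda$, the sections $y\in H^0(L_1)$ with
$y(u_1+\lambda u_2)\in Y$ form a cone of codimension at most $s(\alpha)$. As
$h^0(L_1)>d\,s(\alpha)$, these $d$ cones share a non-zero element $y$.

The corresponding powers $(u_1+\lambda u_2)^{d-1}$ span the forms of degree $d-1$
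in $u_1,u_2$, since the characteristic exceeds $d$. Hence $\alpha$ vanishes on
$y^{d-1}u_1^iu_2^{d-1-i}H^0(L)$ for $0\leq i<d$. For any $i\geq0$ there is an exact
sequence
$$
0\longrightarrow L_1\otimes L_2^i\longrightarrow(L\otimes L_2^i)^{\oplus2}
\xrightarrow{(u_1,u_2)}L\otimes L_2^{i+1}\longrightarrow0,
$$
and $H^1(L_1\otimes L_2^i)=0$ because $a\geq2g$. It follows that $\alpha$ vanishes
on $y^{d-1}H^0(L\otimes L_2^{d-1})$. In other words, it factors through $d-1$ times
the divisor of $y$.
\end{proof}

This gives only a weak lower bound for each individual $s(\alpha)$. The next lemma
says that much more is true for most $\alpha$.

\begin{lemma}\label{lem:dim}
The cone $W_s=\{\alpha:s(\alpha)\leq s\}$ has dimension at most $3ds/n+2dg$.
\end{lemma}

\begin{proof}
Put $e'=e-2g$. Choose a point of $C$, a local parameter $z$ there, and a local
trivialisation of $L$. For $0\leq i\leq e'$ there is a section $y_i$ of $L$ whose
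expansion begins with $z^i$. For $0\leq j\leq de'$, let $\alpha_j$ be the
functional which extracts the coefficient of $z^j$. Then
$\alpha_j(y_{i_1}\cdots y_{i_d})$ is $0$ if $i_1+\dots+i_d>j$, and is $1$ if
$i_1+\dots+i_d=j$. So the $\alpha_j$ are linearly independent, and their span $H$
has codimension at most $2dg$. It is enough to prove that $u=\dim(W_s\cap H)$ is at
most $3ds/n$.

Give the index $i$ the weight $\omega_i=(e'-i)^2$, which is strictly decreasing and
strictly convex. Write $j=di+a$ with $0\leq a<d$. Among the $d$-tuples of indices
with sum at most $j$, the total weight is least precisely for those with $d-a$
entries equal to $i$ and $a$ entries equal to $i+1$. Indeed, the weight drops if we
raise an entry, or if we move together two entries that differ by at least $2$. Let
$w_j$ be this least weight, and consider the form
$$
G_{\tau,\bc}(\xi_0,\dots,\xi_{e'})=\sum_{j=0}^{de'}c_j\tau^{-w_j}
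\alpha_j\Bigl(F\Bigl(\sum_{i=0}^{e'}\tau^{\omega_i}y_i\xi_i\Bigr)\Bigr)
$$
in vectors $\xi_i\in\Fbar^{\,n}$. Its coefficients are polynomial in $\tau$ and
linear in $\bc=(c_j)$. If $\Phi$ is the symmetric multilinear form attached to $F$,
then
$$
G_{0,\bc}=\sum_{j=di+a}c_j\binom da
\Phi(\underbrace{\xi_i,\dots,\xi_i}_{d-a},\underbrace{\xi_{i+1},\dots,\xi_{i+1}}_{a}).
$$

For $\tau\neq0$, the form $G_{\tau,\bc}$ is a linear pull-back of $\alpha(F(\x))$,
with $\alpha=\sum_jc_j\tau^{-w_j}\alpha_j$. Thus the cone
$\{\bc:s(G_{\tau,\bc})\leq s\}$ has dimension at least $u$ for every $\tau\neq0$.
By semicontinuity the same is true for $\tau=0$. A set of dimension $u$ is not
covered by the coordinate subspaces of smaller dimension. So we can find $\bc$ with
at least $u$ non-zero entries such that $s(G_{0,\bc})\leq s$.

There are at least $u/d$ indices $i$ for which $c_{di+a}\neq0$ for some
$0\leq a<d$. Select a set $I$ of at least $u/(3d)$ of them, all in one residue
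class modulo $3$. For $i\in I$ we substitute $\xi_i=\lambda_i\eta_i$ and
$\xi_{i+1}=\lambda_i'\eta_i$, omitting the latter if $i=e'$. We set all the other
vectors equal to zero. Each term of $G_{0,\bc}$ involves at most two consecutive
indices, and so the result is
$$
\sum_{i\in I}P_i(\lambda_i,\lambda_i')F(\eta_i),\qquad
P_i(\lambda,\lambda')=\sum_{a=0}^dc_{di+a}\binom da\lambda^{d-a}\lambda'^{a},
$$
where $c_j=0$ for $j>de'$. None of the binary forms $P_i$ is zero, since the
characteristic exceeds $d$. Choosing the scalars so that no
$P_i(\lambda_i,\lambda_i')$ vanishes, we conclude that $s\geq n\#I\geq nu/(3d)$.
\end{proof}

\section{The minor arcs}\label{s:minor}

We pass from dimensions to point counts by means of the following standard fact.

\begin{lemma}\label{lem:bezout}
Let $V$ be an affine algebraic set over $\Fbar$, cut out by $R$ equations of degree
at most $D$. If the image of $V$ under a coordinate projection has dimension at
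most $u$, then it contains at most $D^Rq^u$ points with coordinates in $\FF_q$.
\end{lemma}

\begin{proof}
The degrees of the components of $V$ sum to at most $D^R$, and this sum does not
increase on taking the closure of a linear image (see Heintz \cite{heintz}). An
irreducible variety of dimension $u$ and degree $D'$ has at most $D'q^u$ points
with coordinates in $\FF_q$. This is seen by induction, on slicing with a
non-constant coordinate.
\end{proof}

\begin{lemma}\label{lem:count}
For $0\leq s\leq N$, there are at most $c^eq^{s/4+2dg}$ functionals $\alpha$ over
$\FF_q$ with $s(\alpha)\leq s$.
\end{lemma}

\begin{proof}
Since $n\geq12d$, Lemma \ref{lem:dim} gives $\dim W_s\leq s/4+2dg$. This settles
the case $s=N$, where $W_s$ is the whole space. Suppose that $s<N$.

Let $\mathcal I$ be the set of pairs $(\alpha,\x)$, with $\x\in\PP^{N-1}$ in the
singular locus of $\alpha(F(\x))$. The part of $\mathcal I$ on which $s(\alpha)=s'$
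has dimension at most $s'/4+2dg+N-1-s'$. Let $\mathcal I'$ be obtained by
confining $\x$ to $N-1-s$ general hyperplanes. The corresponding part of
$\mathcal I'$ has dimension at most $s'/4+2dg+s-s'$, which does not exceed
$s/4+2dg$ when $s'\geq s$. When $s'<s$, it projects into $W_s$. Hence the
projection of $\mathcal I'$ to the space of functionals has dimension at most
$s/4+2dg$.

This projection contains $W_s$, since a projective variety of dimension at least
$N-1-s$ meets any $N-1-s$ hyperplanes. In each of the $N$ standard charts,
$\mathcal I'$ is cut out by at most $2N$ equations of degree at most $d$. We finish
by applying Lemma \ref{lem:bezout} and recalling that $N\leq2ne$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:curve}]
By \eqref{eq:S} and Lemma \ref{lem:count}, for any $s_0\geq0$ we have
\begin{equation}\label{eq:sum}
\sum_{s(\alpha)\geq s_0}|S(\alpha)|\leq c^eq^{2dg-s_0/4}.
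\end{equation}
Suppose that \eqref{eq:range} holds. If $s(\alpha)<e/(4d^2)$, then the number $a$
in Lemma \ref{lem:inverse} is less than $e/(2d)$, and that lemma places $\alpha$ in
the major arcs. Taking $s_0=e/(4d^2)$ in \eqref{eq:sum}, we see that the minor arcs
contribute at most
$$
c^eq^{-e/(32d^2)}\leq2^{-e}
$$
in modulus. Together with \S\ref{s:circle}, this proves (ii), and also (i) in the
range $g\leq e/(64d^3)$. If instead $g>e/(64d^3)$, then $c^e\leq q^g$, and (i)
follows from \eqref{eq:orth} and \eqref{eq:sum} with $s_0=0$.

For (iii) we take $C=\PP^1$, $L=\cO(1)$ and $\Sigma$ empty. The only major arc is
$\alpha=0$, whence $M(L)\geq\frac12q^{2n-d-1}$. There are at most $(q+1)q^n$ pairs
of linearly dependent vectors in $\FF_q^n$, so some solution parametrises a line.
\end{proof}

\section{Curves on ruled surfaces}\label{s:ruled}We return to the conventions of \S\ref{s:fields} concerning $E$, $C$ and $g$. Let
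$$
\cV=\cO(a_1)\oplus\cO(a_2),\qquad a_1\geq a_2\geq0,\qquad\delta=a_1+a_2,
$$
be a vector bundle on $\PP^1$, and let $\PP(\cV)$ be the surface of its rank one
quotients. We write $R(\cV,e)$ for the number of prime divisors
$\Gamma\subset\PP(\cV)$ over $\FF_q$ that have degree $m$ over $\PP^1$, and on
which the tautological bundle has degree $e$.

Such a divisor is cut out by a section of $\Sym^m\cV\otimes\cO(e-m\delta)$. We
regard this section as a binary form $G$ of degree $m$, whose $i$th coefficient
$G_i$ is a section of $\cO(e_i)$, where
$$
e_i=e-ia_1-(m-i)a_2.
$$
We have
$$
\sum_{i=0}^m(e_i+1)=(m+1)(e+1)-\binom{m+1}2\delta=:\varpi.
$$

\begin{lemma}\label{lem:ruled}
Let $m\geq 2$. Then the following hold.
\begin{itemize}
\item[(i)] We have $R(\cV,e)\leq q^\varpi$.
\item[(ii)] For fixed $\cV$ we have $R(\cV,e)\sim q^\varpi/((q-1)\zeta_K(m+1))$ as
$e\to\infty$.
\item[(iii)] For fixed $\cV$, only $o(q^{(m+1)e})$ of the divisors $\Gamma$ have a
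function field with $g\leq(m-2)e$.
\end{itemize}
\end{lemma}

\begin{proof}
If $G$ is irreducible then $G_0$ and $G_m$ are non-zero, so that every $e_i$ is
non-negative. There are then $q^\varpi$ forms in all, which proves (i).

By M\"obius inversion, the number of forms whose coefficients have no common zero
is asymptotic to $q^\varpi/\zeta_K(m+1)$. If such a form is reducible over $K$,
then its divisor is a sum of two effective divisors. These have degrees $m',m''$
between $1$ and $m-1$ over $\PP^1$, and tautological degrees $e',e''\geq0$ with sum
$e$. There are at most $q^{(m'+1)(e'+1)+(m''+1)(e''+1)}$ choices for each set of
degrees, and so $O(eq^{me})$ in total. This proves (ii).

For (iii), let $\Delta$ be the discriminant of a binary form of degree $m$. It is a
form of degree $2m-2$, which is absolutely irreducible in odd characteristic. The
divisor of $\Delta(G)$ has degree $(2m-2)e-m(m-1)\delta$, and it is the
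discriminant of $\Gamma$ over $\PP^1$. It exceeds the discriminant of the function
field, which has degree at most $2g+2m$, by twice an effective divisor. When
$g\leq(m-2)e$, the last divisor has degree at least $e-O_\cV(1)$. For large $e$ we
can therefore write
\begin{equation}\label{eq:square}
\Delta(G)=Q_1^2Q_2
\end{equation}
over $\Fbar$, where $Q_1$ is a non-zero section of $\cO(u)$, with
$u=\lfloor e/4\rfloor$.

We claim that the forms $G$ with this property have codimension at least $u/(2m)$.
For $k\geq1$, consider the cone of vectors in $(\Fbar[z]/(z^{2k}))^{m+1}$ on which
$\Delta$ vanishes. Its codimension is at least $2$, as one sees modulo $z^2$ from
the fact that $\Delta$ is squarefree. Its codimension is also at least $k/(m-1)$,
as one sees by restricting to the multiples of a constant vector on which $\Delta$
is non-zero. Hence the codimension is at least $1+k/(2m)$.

Now suppose that $Q_1$ has $l$ distinct zeros. Since $2u\leq e_i$ for large $e$,
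the restriction of $G$ to the divisor of $Q_1^2$ can be prescribed arbitrarily. So
divisibility by $Q_1^2$ is a condition of codimension at least $l+u/(2m)$. The
zeros of $Q_1$ depend on $l$ parameters, and the claim follows.

Once we normalise one of the $u+1$ coefficients of $Q_1$ to be $1$, the identity
\eqref{eq:square} consists of at most $2me$ equations of degree at most $2m$ in the
coefficients of $G,Q_1,Q_2$. By Lemma \ref{lem:bezout}, at most
$c^eq^{\varpi-u/(2m)}$ forms $G$ over $\FF_q$ occur. This is $o(q^{(m+1)e})$, since
$q$ is large.
\end{proof}

We shall use these divisors to count pairs $(E,L)$. Say that a pair has a
\emph{model of type $(\cV,b)$} if there is a map $\cV\to\pi_*L$ whose two
components are non-zero, have a ratio that generates $E$ over $K$, and have a
divisor $D$ of common zeros of degree $b$ on $C$. The surjection
$\pi^*\cV\to L(-D)$ then maps $C$ birationally onto a divisor $\Gamma$ counted by
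$R(\cV,e-b)$. The pair can be recovered from $\Gamma$ and $D$. By \eqref{eq:zeta},
there are $O(q^{2b})$ effective divisors of degree $b$ on $C$. The number of pairs
with $\deg L=e$ and a model of type $(\cV,b)$ is therefore
\begin{equation}\label{eq:model}
\ll q^{2b}R(\cV,e-b)\ll q^{(m+1)e-(m-1)b-\binom{m+1}2\delta}.
\end{equation}

\begin{lemma}\label{lem:pairs}
There are $O(q^{(m+1)e})$ generating pairs $(E,L)$ with $[E:K]=m$ and $\deg L=e$.
For only $O(q^{(m/2+6)e})$ of them is there a field strictly between $K$ and $E$.
\end{lemma}

\begin{proof}
Fix a non-zero section $y_1$ of $L$. Given two distinct $K$-embeddings of $E$, the
sections $y$ for which they agree on $y/y_1$ form a proper $\FF_q$-subspace of
$H^0(C,L)$. When $q>m^2$ these subspaces do not cover $H^0(C,L)$, and so
$E=K(y_2/y_1)$ for some section $y_2$. Thus the pair has a model of type
$(\cO^2,b)$ for some $b$. The first statement follows on summing \eqref{eq:model}
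over $b$.

Now let $E'$ be an intermediate field, with $m'=[E':K]\geq2$ and
$m''=[E:E']\geq2$. The norm $L'$ of $L$ is a line bundle of degree $e$ on the curve
of $E'$. The norm of $y_1T-y_2$ is a polynomial of degree $m''$ in $T$, whose
coefficients are sections of $L'$. Since $y_2/y_1$ is a root, $E$ has degree at
most $m''$ over the field generated by $K$ and the ratios of these coefficients.
That field must be $E'$, and so $(E',L')$ is generating.

By the first statement there are $O(q^{(m'+1)e})$ choices for $(E',L')$. There are
then $O(q^{(m''+1)e})$ choices for the polynomial, which determines $E$ and
$L(-D)$, and $O(q^{2e})$ choices for $D$. The proof is completed by the inequality
$m'+m''\leq m/2+2$.
\end{proof}

\section{Fields of large genus}\label{s:large}

We are now ready to prove Theorem \ref{thm:all}. Put $\kappa=\max\{n-d,m+1\}$, and
call a contribution \emph{negligible} if it is $o(q^{\kappa e})$. In the light of
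Lemma \ref{lem:small}, we need only consider points with $2g>e$. We shall show that
their number is negligible if $m\leq n/2$, and is
$$
B_mq^{(m+1)e}+o(q^{\kappa e})
$$
if $m>n/2$. This suffices, since $m+1\geq n-d$ implies that $m>n/2$.

Let $(E,L)$ be the pair attached to such a point, and write
$$
\pi_*L=\cO(a_1)\oplus\dots\oplus\cO(a_m),\qquad a_1\geq\dots\geq a_m.
$$
The rank $r\geq2$ of the pair is the number of non-negative $a_i$. The bundle
$L\otimes\pi^*\cO(-a_1)$ has a non-zero section, so $a_1\leq e/m$. Putting
$\delta=a_1+a_2$, we have $a_i\leq\delta/2$ for $i\geq2$. Thus
\begin{equation}\label{eq:h0}
h^0(L)\leq\frac{r\delta}2+r\leq\frac{re}m+r.
\end{equation}
The pair arises from at most $q^{nh^0(L)}$ points. We distinguish five cases, which
between them cover all the points. Any overlap is harmless, as only the last case
fails to be negligible.

\subsection*{Case 1: $r\geq20$ or $m\leq n/10$}

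Lemma \ref{lem:genus}(ii) gives $g\leq\gamma e$, with $\gamma=\max\{m,n\}/10$.
Since $n\geq12d$,
$$
4\gamma+\frac n2\leq\frac9{10}\max\{m,n\}<\kappa.
$$
The contribution is therefore negligible, by \eqref{eq:middle}.

\subsection*{Case 2: $r\leq19$ and $n/10<m\leq n/2$}

By Lemma \ref{lem:pairs} and \eqref{eq:h0}, the number of points is
$O(q^{(m+1+19n/m)e})$. The exponent is convex in $m$, whence
$$
m+1+\frac{19n}m\leq\max\left\{\frac n{10}+191,\ \frac n2+39\right\}<\frac{11n}{12}
$$
for $n\geq240$. As $11n/12\leq n-d$, this is again negligible.

\subsection*{Case 3: $r\leq19$, $m>n/2$ and $E/K$ has an intermediate field}

Now $19n/m<38$ and $m>120$. The second part of Lemma \ref{lem:pairs} and
\eqref{eq:h0} bound the number of points by $O(q^{(m/2+44)e})$, and $m/2+44<m+1$.

\subsection*{Case 4: $3\leq r\leq19$, $m>n/2$ and $E/K$ has no intermediate field}

Let $\cV=\cO(a_1)\oplus\cO(a_2)$. The ratio of the two components of the inclusion
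$\cV\to\pi_*L$ does not lie in $K$, and so it generates $E$. Hence the pair has a
model of type $(\cV,b)$ for some $b\geq0$. By \eqref{eq:h0} we have
$nh^0(L)\leq19m\delta+19n$. It follows from \eqref{eq:model} that a given triple
$(a_1,a_2,b)$ contributes
$$
\ll q^{(m+1)e}\,q^{-(m-1)b}\,q^{-(\binom{m+1}2-19m)\delta}.
$$
Since $m>120$, the product of the last two factors is summable over all triples.

Next we fix the triple. Lemma \ref{lem:genus}(ii) gives $g\leq2me/3$, and this is
at most $(m-2)(e-b)$ for large $e$. According to Lemma \ref{lem:ruled}(iii), there
are then only $o(q^{(m+1)e})$ possibilities for $\Gamma$. Each of them accounts for
a bounded number of points. The total contribution is negligible, by dominated
convergence.

\subsection*{Case 5: $m>n/2$ and the point lies on a line}

This case includes all points with $r=2$ and $m>n/2$. The line $\ell$ is spanned by
the conjugates of the point, so it is unique and defined over $K$. It meets $X$ in
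at least $m>d$ distinct points, and is therefore contained in $X_K$.

A line over $K$ corresponds to a quotient bundle $\cO^n\to\cV$ of rank $2$ on
$\PP^1$, whose degree is $h(\ell)$. Being globally generated, $\cV$ has the shape
considered in \S\ref{s:ruled}. The points of degree $m$ and height $e$ on $\ell$
correspond to the divisors counted by $R(\cV,e)$. For a fixed line, parts (ii) and
(iii) of Lemma \ref{lem:ruled} show that the number with $2g>e$ is asymptotic to
$$
\frac{q^{m+1}}{(q-1)\zeta_K(m+1)}\,q^{-\binom{m+1}2h(\ell)}\,q^{(m+1)e}.
$$
Part (i) gives an upper bound of the same order, uniformly in $\ell$.

There are $O((h+1)q^{nh})$ lines of height $h$ in $\PP^{n-1}_K$, and
$n<2m<\binom{m+1}2$. Thus the series defining $B_m$ converges, and we may sum over
$\ell$ by dominated convergence to obtain $(B_m+o(1))q^{(m+1)e}$. Finally, $B_m$ is
positive by Theorem \ref{thm:curve}(iii). This establishes Theorem \ref{thm:all}.

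\end{document}
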